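\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\del}{\partial}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calT}{{\mathcal T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inter}{int}

\begin{document}
\title{Properly embedded minimal surfaces of every conformal type in $\HH^2\times\RR$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every open Riemann surface admits a proper conformal minimal embedding into $\HH^2\times\RR$, and that every compact Riemann surface with finitely many punctures admits one with finite total curvature. In particular, there are embedded examples of finite total curvature with any genus and only one or two ends. The surfaces are assembled from copies of the Scherk graph over an ideal square.
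\end{abstract}

\section{Introduction}
Which Riemann surfaces can be properly embedded as minimal surfaces in a given three-manifold? Every open Riemann surface has a proper conformal minimal immersion into $\RR^3$ \cite{AL}, and a proper conformal minimal embedding into $\RR^5$ \cite{AFL}. In codimension one, however, embeddedness is usually very restrictive. The disk has no proper conformal minimal embedding into $\RR^3$ \cite{MeR}, and a complete embedded minimal surface of finite total curvature in $\RR^3$ with at most two ends is a plane or a catenoid \cite{Sch}. In this paper we answer the question for $\HH^2\times\RR$, both in general and within the class of surfaces of finite total curvature.

If no condition is placed on the curvature, the topological version of the question is understood. Mart\'{\i}n and Rodr\'{\i}guez \cite{MaR} realized every planar domain, and Coskunuzer \cite{Cos} then realized every open orientable surface, as conjectured by Ros. These constructions do not prescribe the conformal structure. That the conformal structure can be unexpected was shown by Collin and Rosenberg \cite{CR}, who found entire minimal graphs over $\HH^2$ which are conformally the plane.

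For finite total curvature even the topological question has been open. A complete minimal surface of this kind is conformally a compact Riemann surface with finitely many punctures, and each of its ends is asymptotic to a geodesic polygon at infinity \cite{HR,HNST,HMR}. The examples of genus zero include the vertical planes, the Scherk graphs \cite{NR,CR} and their twisted versions \cite{PR}, and the horizontal catenoids and $k$-noids \cite{MoR,Pyo}. The first examples of positive genus are due to Mart\'{\i}n, Mazzeo and Rodr\'{\i}guez \cite{MMR}, who glued horizontal catenoids to obtain embedded surfaces of genus $g$ with $k\ge k_0(g)$ ends. They suggested that embeddedness may force a lower bound for $k$ in terms of $g$. Castro-Infantes and Manzano \cite{CM} later found Alexandrov-embedded examples of genus one with any $k\geq3$. All these examples of positive genus have ends asymptotic to vertical planes, and such a surface needs at least three ends. Castro-Infantes and Rodr\'{\i}guez \cite{CIR} ask for the least possible number of ends, and expect examples of positive genus with one or two ends of a more general type. Hauswirth, Nelli, Sa~Earp and Toubiana \cite{HNST} had already asked whether the ends of an embedded two-ended example must be asymptotic to vertical planes.

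Our main results are the following. Riemann surfaces are assumed to be connected.

\begin{thm}\label{main1}
Every open Riemann surface admits a proper conformal minimal embedding into $\HH^2\times\RR$. The Gauss curvature of the embedding can be bounded by an absolute constant.
\end{thm}

\begin{thm}\label{main2}
Let $M$ be the complement of a nonempty finite set in a compact Riemann surface. Then $M$ admits a proper conformal minimal embedding into $\HH^2\times\RR$ with finite total curvature.
\end{thm}

A properly embedded minimal surface in $\HH^2\times\RR$ is orientable and noncompact. In view of this and of the structure theory recalled above, each theorem gives the complete list of conformal types in its class. Forgetting the conformal structure, we obtain

\begin{cor}\label{topol}
For every $g\ge0$ and every $k\ge1$ there is a properly embedded minimal surface in $\HH^2\times\RR$ with finite total curvature, genus $g$ and $k$ ends.
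\end{cor}

Thus the genus imposes no bound on the number of ends. None of the ends which we construct is asymptotic to a vertical plane, so the question in \cite{HNST} has a negative answer, in every genus. For the same reason, we make no claim about the narrower class of surfaces with vertical planar ends. Nor do we try to minimize the total curvature.

We construct the height function first. It is the imaginary part of a holomorphic function $W$ on the given Riemann surface. The component in $\HH^2$ is recovered from a solution of the sinh-Gordon equation in the flat metric $|dW|^2$, subject to a period problem. If the critical points of $W$ are far apart in this metric, the surface is close to a Scherk graph near each of them and to a vertical plane elsewhere. We exhibit a configuration of six Scherk graphs which closes up to an annulus, and one of eleven which closes up to a punctured torus. Both are embedded and have a nondegenerate period problem. Suppose that all the topology of the surface is carried by such configurations, and that they are widely separated in the direction of $\re W$ from each other and from the remaining critical points. Then the projection to $\HH^2$ follows a quasi-isometrically embedded tree, which gives properness and embeddedness. What remains is a problem in one complex variable, namely to find a function $W$ with this pattern of critical points.

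Several ingredients are borrowed. The representation by the sinh-Gordon equation is that of \cite{HR,HST}. The exponential decay of its solutions, and the resulting picture of a harmonic map with large Hopf differential, go back to Wolf \cite{Wolf} and Minsky \cite{Min}; see also \cite{HTTW}, and \cite{LLX} for recent work on harmonic maps from punctured surfaces to $\HH^2$. Inserting a model solution at each zero of the differential is familiar from the Hitchin equations \cite{MSWW}. Finally, our pieces are joined along distant vertical lines, as are the summands in \cite[\S5]{MMR}.

The paper is organized as follows. In \S\ref{sec:blocks} we describe the building blocks and prove their nondegeneracy. In \S\ref{sec:adm} we introduce the class of functions $W$ to be used and solve the sinh-Gordon equation for them. Embeddedness and the period problem are treated in \S\ref{sec:emb}. In \S\ref{sec:exist} we construct the required functions on an arbitrary open Riemann surface and prove the theorems.

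\section{Scherk blocks}\label{sec:blocks}
We first recall how a minimal surface is recovered from its height function, and then describe the three pieces from which all our surfaces are made.

\medskip
\noindent{\bf The sinh-Gordon equation:}
Let $W=x+it$ be a holomorphic function on a Riemann surface $M$ with only simple critical points, and let $Z$ be the set of these. Near $v\in Z$ we use a coordinate $z$ with $W=W(v)+z^2$. Distances, gradients and the Laplacian $\Delta=\del_x^2+\del_t^2$ on $M$ refer to the flat metric $|dW|^2$. A curve is horizontal if $t$ is constant on it, and vertical if $x$ is. Given signs $\sigma_v=\pm1$, we consider functions $\omega$ such that
\begin{equation}\label{SG}
\Delta\omega=\sinh\omega\cosh\omega\ \text{ on } M\setminus Z,\qquad \sigma_v\omega+\log|z|\ \text{ is smooth near each } v\in Z.
\end{equation}

Identify $G=\mathrm{PSL}_2(\RR)$ with the bundle of positive orthonormal frames of $\HH^2$. Isometries act on the left, and the geodesic flow in the direction of the first vector is right multiplication by a one-parameter subgroup $A(x)$. We look for a frame $\Phi=(F,e_1,e_2)$ with
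\begin{equation}\label{frame}
dF=\cosh\omega\,dx\;e_1+\sinh\omega\,dt\;e_2,\qquad \nabla e_1=(\omega_x\,dt-\omega_t\,dx)\,e_2 .
\end{equation}
These equations prescribe $\Phi^{-1}d\Phi$, and their integrability condition is \eqref{SG}. Hence $\Phi$ exists locally on $M\setminus Z$ and is unique up to left multiplication. They also give $\nabla_xF_x+\nabla_tF_t=0$. So $X=(F,t)$ is a conformal minimal immersion, with metric $\cosh^2\omega\,|dW|^2$ and Gauss curvature
\begin{equation}\label{curv}
K=-\frac{\Delta\log\cosh\omega}{\cosh^2\omega}=-\tanh^2\omega-\frac{|\nabla\omega|^2}{\cosh^4\omega}.
\end{equation}

Near $v\in Z$, put $h=\sigma_v\omega+\log|z|$ and rotate $(e_1,e_2)$ through the angle $\sigma_v\arg z$. If $\sigma_v=1$, the complex coframe becomes $e^hdz+e^{-h}\bar z^2d\bar z$ and the connection form becomes $*dh$. If $\sigma_v=-1$, the first is conjugated and the second changes sign. These forms are smooth. Therefore $\Phi$ is single-valued around $v$, and $X$ extends over $v$ as an immersion. The only obstruction to defining $X$ on all of $M$ is thus the \emph{holonomy} $\pi_1(M)\to G$ of \eqref{frame}.

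\medskip
\noindent{\bf The Scherk graph:}
An \emph{ideal square} is an ideal quadrilateral congruent to the one with vertices $\pm1,\pm i$ in the disk model. The \emph{midpoint} of a side is its closest point to the center. Write $[a,b]$ for the geodesic oriented from $a$ to $b$. If $a,b,c,d$ are consecutive vertices of an ideal square $Q$, the \emph{flip} in $Q$ is the replacement
\[
[a,b],\ [c,d]\ \longrightarrow\ [a,d],\ [c,b].
\]
Its sign is $+1$ if $a,b,c,d$ are in counterclockwise order, and $-1$ otherwise. The \emph{Scherk graph} of the flip is the minimal graph over $Q$ with boundary values $-\infty$ on the two old geodesics and $+\infty$ on the two new ones. It exists, is unique up to vertical translation, and is complete with total curvature $-2\pi$ \cite{NR,CR}. By uniqueness it inherits the symmetries of $Q$, and we normalize it to contain the diagonals of $Q\times\{0\}$.

\begin{lem}\label{scherk}
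There is an even solution $\omega_*>0$ of \eqref{SG} for $W=z^2$ on $\CC$, tending to $0$ at infinity, with the following properties. The Scherk graph of a flip of sign $\sigma$ is given by a solution $\Phi_*$ of \eqref{frame} with $\omega=\sigma\omega_*$. The two quadrants where $t<0$ correspond to the old geodesics and the other two to the new ones. Quadrants adjacent along a ray $\{t=0,\ x<0\}$ correspond to geodesics with the same initial point. Along the ray $\{x=0\}$ in each quadrant, $\Phi_*$ converges to the frame at the midpoint of the corresponding geodesic whose first vector is the oriented tangent.
\end{lem}
\begin{proof}
We use the following facts from \cite{HR,HNST}. A simply connected complete minimal surface of total curvature $-2\pi m$ is conformally $\CC$, its height is the imaginary part of a polynomial $W$ of degree $m+1$, and the vertical component $N_3$ of its normal tends to $0$ at infinity. Here $m=1$, so we may take $W=z^2$, with $z=0$ the center of the graph. Define $\omega_*$ by $\tanh\omega_*=|N_3|$. Then the induced metric is $\cosh^2\omega_*|dW|^2$, so the projection $F$ pulls back the hyperbolic metric to $\cosh^2\omega_*dx^2+\sinh^2\omega_*dt^2$. This gives \eqref{SG}, and it gives \eqref{frame} with $\omega=\pm\omega_*$ according as $F$ preserves or reverses orientation. The half-turn about the center of $Q$ acts by $z\mapsto -z$, so $\omega_*$ is even.

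The function $x$ has alternating signs on the four half-diagonals. We orient the surface so that $x<0$ on those leading to $a$ and $c$. The curves of reflection symmetry, which project to the segments from the center to the midpoints, are orthogonal to the level curves of $t$. They therefore make up the set $\{x=0\}$. Along them $e_1$ is perpendicular to the segment and points towards the side of $b$ or $d$, which proves the last assertion. Near $[a,b]$ the height increases into $Q$, so $F$ preserves orientation exactly when $Q$ is to the left of $[a,b]$, that is, when $\sigma=1$.
\end{proof}

\medskip
\noindent{\bf Three sequences of flips:}
Fix $n\in\{1,2,3\}$. For $0\le j<n$ let $Q^j$ be the ideal square in the disk model with vertices
\[
p_k^j=\exp\big(i(k\pi/2+j\pi/10)\big),\qquad k\in\ZZ/4\ZZ .
\]
We start with the two \emph{long} geodesics $[p_0^0,p_1^0]$ and $[p_2^0,p_3^0]$, and flip them in $Q^0$. If $n>1$, we next move the four endpoints of the resulting long geodesics from $p_k^0$ to $p_k^1$, in the order $k=0,2,1,3$, and then flip in $Q^1$. If $n=3$, we move the endpoints to $p_k^2$ in the same way and flip in $Q^2$.

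Each move is itself effected by an \emph{auxiliary} flip. Suppose that a long geodesic has endpoints $a$ and $b$, and that $b$ is to be moved to $b'$. There is a unique $c$ on the short arc from $b$ to $b'$ such that $a,b,c,b'$ are the vertices of an ideal square; if $a=\infty$ in the half-plane model, then $c=(b+b')/2$. We flip the long geodesic together with the suitably oriented \emph{short} geodesic joining $c$ and $b'$. The result is a long geodesic joining $a$ and $b'$ and a short one joining $b$ and $c$. The short geodesics to be used in this way are regarded as present from the start, and the ones produced are kept until the end.

We obtain a sequence of $5n-4$ flips acting on a collection of $4n-2$ oriented geodesics. We call it the \emph{model of type $n$}. We denote its flips by $v$, their squares by $Q_v$ and their signs by $\sigma_v$. It has the following property.
\begin{itemize}
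\item[(E)] At each stage the geodesics present are disjoint and have no endpoints in common. Each closed square $Q_v$ is disjoint from those geodesics which are present at the flip $v$ but take no part in it.
\end{itemize}
Indeed, the endpoints form four clusters, lying on the arcs from $p_k^0$ to $p_k^{n-1}$, and at each stage every one of them belongs to exactly one geodesic. A short geodesic joins two neighbouring endpoints, so it misses the convex hull of all the others. A long geodesic, and the square of any auxiliary flip applied to it, has its vertices in two adjacent clusters, while the other long geodesic joins the two remaining clusters.

Let $\Gamma_n$ be the graph whose vertices are the flips and whose edges are the geodesics which are created by one flip and removed by another. It is a chain of $n-1$ hexagons. Each hexagon consists of two paths leading from the flip in $Q^j$ to the flip in $Q^{j+1}$.

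We can choose arclength parametrizations $\gamma(x)$ of all the oriented geodesics of the model, and numbers $\xi_v$, so that
\begin{equation}\label{xi}
\gamma(\xi_v)\ \text{ is the midpoint of the side $\gamma$ of $Q_v$, for all four sides of every $Q_v$.}
\end{equation}
To see this, set $\xi_v=0$ for the first flip and propagate \eqref{xi} along $\Gamma_n$. The two paths of a hexagon give the same result, because the half-turn about the origin interchanges their oriented geodesics and their squares. Let $g_\gamma\in G$ be the frame at $\gamma(0)$ with first vector $\gamma'(0)$. We fix $B$ with $B\geq|\xi_v|+2$ for all flips of all three models.

\medskip
\noindent{\bf The period map:}
In each hexagon select three of the four auxiliary flips. A \emph{parameter} $s\in\RR^{3(n-1)}$ assigns a number $s_v$ to each selected flip, and we put $s_v=0$ for the others. For sides $\gamma,\gamma'$ of $Q_v$ set
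\begin{equation}\label{trans}
T_{\gamma\gamma'}(s)=A(s_v)\,g_\gamma^{-1}g_{\gamma'}\,A(-s_v).
\end{equation}
To a hexagon with consecutive edges $\gamma_0,\dots,\gamma_5,\gamma_6=\gamma_0$ we associate the product $T_{\gamma_0\gamma_1}(s)\cdots T_{\gamma_5\gamma_6}(s)$. These products are the components of a map $H_n:\RR^{3(n-1)}\to G^{n-1}$.

\begin{prop}\label{nondeg}
We have $H_n(0)=1$, and the differential of $H_n$ at $0$ is invertible.
\end{prop}
\begin{proof}
Each component involves only the three variables of its own hexagon. Let $Y_\gamma$ be the Killing field with $\exp(xY_\gamma)=g_\gamma A(x)g_\gamma^{-1}$. After conjugation by $g_{\gamma_0}$, the component becomes
\[
\prod_{l=0}^5\exp(s_{v_l}Y_{\gamma_l})\exp(-s_{v_l}Y_{\gamma_{l+1}}),
\]
where $v_l$ is the vertex between $\gamma_l$ and $\gamma_{l+1}$. This equals $1$ at $s=0$, and its derivative with respect to $s_{v_l}$ is $Y_{\gamma_l}-Y_{\gamma_{l+1}}$. At an auxiliary flip the two long geodesics share an endpoint $a$, which is initial for both or final for both. If $a=\infty$ in the half-plane model, the two fields are $\pm(w-b)\del_w$ and $\pm(w-b')\del_w$, with the same sign. So the derivative is a nonzero parabolic field fixing $a$. The three selected flips have their points $a$ in different clusters, and three fields $(w-a)^2\del_w$ with distinct $a$ are linearly independent.
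\end{proof}

We fix $\delta\in(0,1)$ so that $H_2$ and $H_3$ map the open balls of radius $2\delta$ diffeomorphically onto their images.

\medskip
\noindent{\bf Blocks:}
Write $S(x_0,L)=\{w\in\CC:|\re w-x_0|<L\}$. Choose a point $w_v=x_0+x_v+it_v$ in this strip for each flip of the model of type $n$, with $t_v$ increasing in the order of the flips. Take one copy of the strip for each of the $4n-2$ initial points of the geodesics. For each $v$, slit the two copies belonging to the initial points involved in that flip, along the horizontal segment to the right of $w_v$, and reglue them crosswise. We call the result the \emph{cover of type $n$} with critical values $w_v$, and we denote its critical point over $w_v$ again by $v$.

For a geodesic $\gamma$ of the model, let $I_\gamma$ be the open interval between the heights of the flips which create and remove it. This is a half-line if $\gamma$ belongs to the first or last collection. Let $R_\gamma$ be the rectangle $\{t\in I_\gamma\}$ in the copy belonging to the initial point of $\gamma$. The cover is the union of these rectangles and of the horizontal crosses through the critical points. The cross through $v$ and the four adjacent rectangles form a disk $U_v$, in which the rectangles are arranged like the quadrants in Lemma~\ref{scherk}.

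If all $x_v=0$, the preimage of the central line is a graph $\widehat\Gamma_n$, obtained from $\Gamma_n$ by attaching a ray for each remaining geodesic. Conversely, a cover of a strip branched only over the central line is determined by the preimage of that line, together with the heights and the cyclic orders at the vertices.

The cover retracts onto $\Gamma_n$, so its Euler characteristic is $2-n$. Its ends correspond to the closed polygons formed by the first and last collections of geodesics together. In the $k$th cluster the short geodesics of these collections form a path from $p_k^0$ to $p_k^{n-1}$. The first and last long geodesics pair off the clusters in the same way if $n=2$, and in different ways if $n=1,3$. There are thus two ends if $n=2$ and one otherwise. So the cover is a disk, an annulus or a punctured torus for $n=1,2,3$ respectively.

A \emph{block of type $n$, size $L$ and parameter $s$} is a cover of type $n$ of a strip $S(x_0,L)$ such that
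\[
x_v=\xi_v+s_v,\qquad |s|\le\delta,\qquad |t_v-t_{v'}|\ge L\ \text{ for } v\ne v'.
\]
Its critical points carry the signs $\sigma_v$ of the model. A block of type $1$ is simply a double cover branched over one point of the central line, and its sign is $+1$.

\section{Admissible functions}\label{sec:adm}
Call a holomorphic function $W$ on an open Riemann surface $M$ \emph{semiproper} if every connected set on which it is bounded is relatively compact. This holds if $M$ has an exhaustion by compact sets on whose boundaries $\min|W|\to\infty$. It is preserved by composition with a semiproper entire function. A semiproper function maps each component of the preimage of a disk properly onto that disk, so it is a covering over any open set free of critical values. It is unbounded on every divergent path, so $|dW|^2$ is complete.

We say that a semiproper $W$ is \emph{$L$-admissible} if there is a nonempty family of pairwise disjoint open subsets of $M$ such that:
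\begin{itemize}
\item[i)] each is a component of some $W^{-1}(S(x_0,L))$, and is identified, as a branched cover, with a block of size $L$;
\item[ii)] these blocks contain all the critical points of $W$;
\item[iii)] their homology generates $H_1(M)$.
\end{itemize}
From now on $L$ is large. Constants denoted $C$ are absolute; in particular they do not depend on $M$, $W$ or $L$.

\subsubsection*{The tree of blocks}
The \emph{core} of a block is the part where $|x-x_0|\le B$. Distinct cores are at least $2(L-B)\ge L$ apart. A component of the complement of their interiors is a complete flat surface bounded by vertical lines. Its universal cover develops isometrically onto a convex set, which must be a vertical strip or half-plane. Since $W$ is single-valued, the component itself is such a strip or half-plane.

Collapse each core, and each vertical line in these components, to a point. This gives a $1$-Lipschitz map $\rho:M\to\calT$ onto a metric graph. The vertices of $\calT$ are the cores and have valence $8n-4\le20$. Its edges are segments of length at least $L$, or rays. The fibers are connected and $\rho$ is surjective on $H_1$, so iii) shows that \emph{$\calT$ is a tree}. By van Kampen's theorem, $\pi_1(M)$ is then the free product of the fundamental groups of the blocks.

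\subsubsection*{Solution of the sinh-Gordon equation}
The balls of radius $L/3$ about the critical points are disjoint, and each is isometric to the corresponding ball for $W=z^2$. On the ball about $v$ put $\psi=\sigma_v\chi\,\omega_*$, where $\chi$ is a standard cutoff which equals $1$ up to distance $L/4$ from $v$ and $0$ beyond $L/4+1$. Put $\psi=0$ elsewhere.

\begin{prop}\label{exist}
If $W$ is $L$-admissible, there is a unique solution of \eqref{SG} with $\omega-\psi$ bounded. It satisfies $|\omega-\psi|\le\epsilon(L)$, where $\epsilon(L)\to0$ as $L\to\infty$, and
\begin{equation}\label{decay}
|\omega(p)|+|\nabla\omega(p)|\le Ce^{-\dist(p,Z)/2}\qquad\text{if }\dist(p,Z)\ge1 .
\end{equation}
If $\ell$ is a vertical segment, of any length, with $\dist(\ell,Z)\ge D\ge1$, then
\begin{equation}\label{vert}
\int_\ell\big(|\omega|+|\nabla\omega|\big)\,dt\le Ce^{-D/6}.
\end{equation}
\end{prop}
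\begin{proof}
Write $q(\omega)=\sinh\omega\cosh\omega$ and $\calE=\Delta\psi-q(\psi)$. The function $\omega_*$ tends to $0$ at infinity, and so do its derivatives by interior estimates. Hence $\epsilon(L):=\sup|\calE|\to0$. The equation for $u=\omega-\psi$ is
\[
\Delta u=q(\psi+u)-q(\psi)-\calE.
\]
It is a smooth semilinear equation on all of $M$, since near a critical point it reads
\begin{equation}\label{eqz}
4u_{z\bar z}=|z|^2e^{2\psi}(e^{2u}-1)-|z|^2e^{-2\psi}(e^{-2u}-1)
\end{equation}
and $|z|^2e^{\pm2\psi}$ are smooth. Because $q'\ge1$, the constants $\pm\epsilon(L)$ are a supersolution and a subsolution. We solve with zero boundary values on an exhaustion of $M$ and pass to a limit.

The difference $u$ of two solutions is bounded and satisfies $\Delta u=cu$ with $c\ge1$. Every point is either the center of a flat unit disk or within distance $1$ of a critical point. Compare $\pm u$ with multiples of the radial solution $I_0(r)$ of $\Delta I=I$, on that unit disk or on the ball of radius $2$ about that critical point. This gives $\sup|u|\le\theta\sup|u|$ for some $\theta<1$, so $u=0$.

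Similarly, $\Delta\omega=c\,\omega$ with $c\geq1$, and $|\omega|\le C$ at distance at least $1/2$ from $Z$. Comparison on the flat disk of radius $r=\dist(p,Z)-1/2$ about $p$ gives $|\omega(p)|\le C/I_0(r)$. Together with interior gradient estimates, this proves \eqref{decay}.

Finally, $\rho$ is constant on $\ell$, and for $p\in\ell$ and $v\in Z$ we have
\[
3\dist(p,v)\ge D+|t(p)-t(v)|+d_\calT(\rho(\ell),\rho(v)).
\]
So the integral in \eqref{vert} is at most $Ce^{-D/6}\sum_{v\in Z}e^{-d_\calT(\rho(\ell),\rho(v))/6}$. A block has at most $11$ critical points, so the sum is at most $22\sum_{k\ge0}20^ke^{-kL/6}\le C$.
\end{proof}

\subsubsection*{Limits of blocks}
In each rectangle $R_\gamma$ of a block let $o_\gamma$ be the point with $x=x_0$ whose height is $L/2$ above the lower endpoint of $I_\gamma$, or $L/2$ below the upper endpoint if there is no lower one. Consider a sequence of $L$-admissible functions with $L\to\infty$, on varying surfaces. In each choose a block of a fixed type, and translate so that $x_0=0$. Suppose that the parameters converge to $s$. We omit the index of the sequence.

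\begin{lem}\label{limit}
In this situation the following hold.
\begin{itemize}
\item[a)] Given $D$ and $\varepsilon>0$, there is $\tau=\tau(D,\varepsilon)$ such that, for large $L$, any solution of \eqref{frame} on $R_\gamma$ has $\Phi(o_\gamma)^{-1}\Phi(x,t)$ within $\varepsilon$ of $A(x)$ whenever $|x|\le D$ and $\dist(t,\del I_\gamma)\ge\tau$.
\item[b)] If $\gamma,\gamma'$ are sides of $Q_v$ and $\Phi$ is a solution on $U_v\setminus\{v\}$, then $\Phi(o_\gamma)^{-1}\Phi(o_{\gamma'})\to T_{\gamma\gamma'}(s)$.
\item[c)] If moreover $s=0$ and $\Phi(o_\gamma)\to g_\gamma$, then $(F,t-t_v)$ converges smoothly, on compact subsets of the $z$-plane, to the Scherk graph of the flip $v$.
\end{itemize}
\end{lem}
\begin{proof}
For large $L$, the region in a) is at distance at least $\tau$ from the complement of $R_\gamma$, and hence from $Z$. By \eqref{frame}, both $\Phi^{-1}\Phi_t$ and $\Phi^{-1}\Phi_x-A'(0)$ are bounded there by $C(|\omega|+|\nabla\omega|)$. Integrate from $o_\gamma$, first vertically using \eqref{vert}, and then horizontally using \eqref{decay}. This proves a).

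By Proposition~\ref{exist} and \eqref{eqz}, $\omega-\sigma_v\omega_*\to0$ smoothly on compact subsets of the $z$-plane. After left multiplication, $\Phi$ therefore converges to the frame $\Phi_*$ of the flip $v$, and $(F,t-t_v)$ converges to its Scherk graph. By Lemma~\ref{scherk} and \eqref{xi}, $\Phi_*$ tends to $g_\gamma A(\xi_v)$ along the vertical ray from $v$ into $R_\gamma$. This ray has abscissa $x_v\to\xi_v+s_v$. So a) gives $\Phi(o_\gamma)\to g_\gamma A(-s_v)$ for each of the four sides. Both b) and c) follow.
\end{proof}

For a block $\beta$ of type $n$, define $\calH(\beta)\in G^{n-1}$ in the same way as $H_n$, with each $T_{\gamma\gamma'}$ replaced by $\Phi(o_\gamma)^{-1}\Phi(o_{\gamma'})$, computed in $U_v$. Its components are the holonomies around the hexagons. By the description of $\pi_1(M)$ above, the holonomy of \eqref{frame} is trivial if and only if $\calH(\beta)=1$ for all blocks. Lemma~\ref{limit} and the compactness of $\{|s|\le\delta\}$ show that, for a block with parameter $s$,
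\begin{equation}\label{close}
\dist\big(\calH(\beta),H_n(s)\big)\le\epsilon_1(L),
\end{equation}
where $\epsilon_1(L)$ depends only on $L$ and tends to $0$ as $L\to\infty$.

\section{From admissible functions to embedded minimal surfaces}\label{sec:emb}
We first show that embeddedness is automatic once the periods are closed.

\begin{prop}\label{embed}
There is an absolute constant $L_0$ with the following property. If $W$ is $L$-admissible with $L\ge L_0$ and its holonomy is trivial, then $X=(F,t):M\to\HH^2\times\RR$ is a proper embedding with $|K|\le C$. If $Z$ is finite, its total curvature is $-2\pi\,\#Z$.
\end{prop}
\begin{proof}
We argue with sequences of such functions for which $L\to\infty$, passing to subsequences freely. In any sequence of blocks of a fixed type, \eqref{close} and the choice of $\delta$ force the parameters to tend to $0$. By Lemma~\ref{limit}~b), we may then apply isometries so that $\Phi(o_\gamma)\to g_\gamma$ for all $\gamma$. A sequence of points $p$ in these blocks with $x-x_0$ bounded is, after passing to a subsequence, of one of two kinds.
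\begin{itemize}
\item[(A)] The points stay at bounded distance from a critical point $v$. Then $F(p)$ converges to a point of $Q_v$, and Lemma~\ref{limit}~c) applies.
\item[(B)] The points lie in a rectangle $R_\gamma$ and $\dist(t(p),\del I_\gamma)\to\infty$. Then, along the horizontal segment through $p$, the map $F$ converges to $\gamma$ in $\mathcal C^1$ on compact sets.
\end{itemize}

\noindent\emph{Step 1. For large $L$, the image under $F$ of each fiber of $\rho$ has diameter at most $C$.} For a vertical line this follows from \eqref{frame} and \eqref{vert}. If it failed for cores, there would be a sequence of points in cores, with $L\to\infty$ and normalized as above, for which $F(p)$ diverges. This is impossible in both cases (A) and (B).

\smallskip
\noindent\emph{Step 2. There is an absolute $C_1$ such that, for each $D$ and all $L\geq L(D)$,}
\begin{equation}\label{localqi}
\big|\,d_{\HH^2}(F(p),F(q))-d_\calT(\rho(p),\rho(q))\,\big|\le C_1\qquad\text{if } d_\calT(\rho(p),\rho(q))\le D.
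\end{equation}
Consider a sequence of such pairs with $L\to\infty$. By Step 1 we may move $p$ and $q$ within their fibers. Suppose first that the distance from $\rho(p)$ to the vertices of $\calT$ tends to infinity. We place $p$ and $q$ on a horizontal segment. By \eqref{decay}, $F$ converges on it to a unit speed geodesic, up to isometries.

Otherwise $p$ and $q$ lie in one block and $x-x_0$ is bounded on them. The edges of $\calT$ at this block correspond to the left and right halves of the rectangles $R_\gamma$, with $\gamma$ in the first collection of the model. We place $p$ and $q$ in these rectangles at heights which are so low that (B) holds. A point at distance $r$ along an edge is then sent, in the limit, to $\gamma(\pm(B+r))$. By (E), these finitely many geodesic rays have distinct endpoints. So the distance between points at parameters $r$ and $r'$ on two different rays differs from $r+r'$ by at most an absolute constant. This proves \eqref{localqi}.

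\smallskip
\noindent\emph{Step 3. Properness.} We use the local-to-global principle for quasi-geodesics \cite[Ch.~3]{CDP}: given $C_1$, there are $D$, $c>0$ and $C_2$ such that a map from an interval to $\HH^2$ which distorts distances up to $D$ by at most $C_1$ takes points at any distance $r$ to points at distance at least $cr-C_2$. Applying this along the geodesics of $\calT$, we find that for large $L$
\begin{equation}\label{qi}
d_{\HH^2}(F(p),F(q))\ge c\,d_\calT(\rho(p),\rho(q))-C_2\qquad\text{for all } p,q\in M.
\end{equation}
A subset of $M$ on which $\rho$ and $t$ are bounded is relatively compact. Hence $X$ is proper.

\smallskip
\noindent\emph{Step 4. Injectivity.} Suppose that $X(p)=X(q)$ with $p\ne q$, along a sequence with $L\to\infty$. Then $t(p)=t(q)$, and $d_\calT(\rho(p),\rho(q))$ is bounded by \eqref{qi}. If $\rho(p)$ moves infinitely far from the vertices, then $p$ and $q$ lie on a horizontal segment of bounded length on which $F$ converges in $\mathcal C^1$ to a geodesic, up to isometries. This is impossible. So both points lie in one block, and each is of kind (A) or (B).

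If both are of kind (A), they are near the same critical point, because the critical heights in a block differ by at least $L$. This contradicts the smooth convergence to the Scherk graph, which is embedded. Suppose that $p$ is near $v$ and that $q\in R_\gamma$ is of kind (B). Then $t_v\in I_\gamma$, so $\gamma$ is present at the flip $v$ and takes no part in it. The common limit of $F(p)$ and $F(q)$ lies in $Q_v\cap\gamma$, contrary to (E). Finally, suppose that $p\in R_\gamma$ and $q\in R_{\gamma'}$ are both of kind (B). Then $\gamma$ and $\gamma'$ are present at the same stage and intersect, so they coincide by (E). This again contradicts the $\mathcal C^1$ convergence on a horizontal segment.

\smallskip
The bound on $K$ follows from \eqref{curv} and \eqref{decay} away from $Z$, and from elliptic estimates for \eqref{eqz} near $Z$. If $Z$ is finite, then $W$ has finite degree, and $K\,dA=-\Delta\log\cosh\omega\,dx\,dt$ is integrable by \eqref{decay}. Near each critical point $\log\cosh\omega+\log|z|$ is smooth, so Stokes' theorem gives the value $-2\pi\,\#Z$.
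\end{proof}

To close the periods we need to vary the parameters of all the blocks independently, on a fixed Riemann surface. Given a finite or countable, possibly empty, list of types $n_i\in\{2,3\}$, let
\[
\calS=\prod_i\{s_i\in\RR^{3(n_i-1)}:|s_i|\le\delta\}
\]
with the product topology. An \emph{$L$-admissible family} on $M$ is a family of $L$-admissible functions $W_s$, $s\in\calS$, continuous for locally uniform convergence, with two properties. First, the blocks of $W_s$ of type greater than $1$ are indexed by $i$, and the $i$th block $\beta_i(s)$ has type $n_i$ and parameter $s_i$. Second, $\beta_i(s)$ and its identification with the model vary continuously with $s$, while its critical points remain fixed in $M$.

\begin{thm}\label{period}
There is an absolute constant $L_1\geq L_0$ such that every $L$-admissible family with $L\ge L_1$ contains a function with trivial holonomy.
\end{thm}
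\begin{proof}
Let $\omega_s$ be the solution for $W_s$ given by Proposition~\ref{exist}. Suppose that $s^k\to s$. On compact sets the critical points of $W_{s^k}$ converge to those of $W_s$, and their signs agree. The bound on $\omega-\psi$ shows that a subsequence of $\omega_{s^k}$ converges smoothly away from the critical points. The limit differs from $\psi$ by a bounded function, whose singularities are removable by \eqref{eqz}. So the limit is $\omega_s$, by uniqueness. It follows that $\calH(\beta_i(s))$ is continuous in $s$.

By \eqref{close} and the choice of $\delta$, for large $L$ the formula
\[
s\longmapsto\Big(s_i-H_{n_i}^{-1}\big(\calH(\beta_i(s))\big)\Big)_i
\]
defines a continuous map of $\calS$ into itself. Since $\calS$ is compact and convex, the Schauder--Tychonoff theorem gives a fixed point. At this point $\calH(\beta_i(s))=H_{n_i}(0)=1$ for every $i$.
\end{proof}

\section{Existence of admissible families}\label{sec:exist}
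Let $M$ be any open Riemann surface. Our functions will be compositions $P\circ f$. The function $f:M\to\CC$ provides the right combinatorics, with no control on the distances between its critical values. The entire function $P$ then pulls these values apart.

We use Runge's theorem with interpolation of finitely many jets: if $K\subset M$ is compact and $M\setminus K$ has no relatively compact component, then functions holomorphic near $K$ can be approximated by functions holomorphic on $M$ having the same jets at finitely many points of $K$. If $M$ is a finitely punctured compact surface, the approximations can be taken meromorphic at the punctures. See \cite{FFW} for a survey.

\subsubsection*{Two approximation lemmas}

\begin{lem}\label{spine}
Let $N\subset M$ be a compact annulus, with $n=2$, or a compact torus with one hole, with $n=3$. Consider a cover of type $n$ whose critical values lie on the central line. Then some closed regular neighbourhood of $\Gamma_n$ in this cover embeds conformally in the interior of $N$, inducing an isomorphism on homology.
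\end{lem}
\begin{proof}
Choose an orientation-preserving diffeomorphism of the cover onto $\inter N$ which is holomorphic near the vertices of $\Gamma_n$. Let $\Sigma$ be the union of $\Gamma_n$ with small closed disks about the vertices. By Mergelyan's theorem \cite[Theorem~16]{FFW}, a $\mathcal C^1$ function on such a union of disks and transverse arcs, holomorphic in the disks, is a $\mathcal C^1(\Sigma)$ limit of functions holomorphic near $\Sigma$. The same holds for maps into $M$, since $M$ embeds in $\CC^3$ as a holomorphic retract of a neighbourhood. A close approximation of our diffeomorphism is injective on $\Sigma$ and has nonzero derivative there. It therefore embeds a neighbourhood of $\Sigma$, and on $\Sigma$ it is homotopic in $N$ to the original map.
\end{proof}

\begin{lem}\label{extend}
Let $K\subset\inter K'$ be smoothly bounded compact subsets of $M$, such that $M\setminus K$ has no relatively compact component. Let $f$ be holomorphic near $K$ with $|f|>a>0$ on $\del K$, let $\Lambda\subset K$ be finite, and let $a'>0$. Then $f$ can be approximated uniformly near $K$ by functions $\tilde f$ which are holomorphic near $K'$, have the same $1$-jets on $\Lambda$, and satisfy
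\[
|\tilde f|>a'\ \text{ on }\del K',\qquad |\tilde f|>a\ \text{ at every critical point in } K'\setminus\inter K.
\]
\end{lem}
\begin{proof}
By Runge's theorem we may assume that $f$ is holomorphic on $M$. Choose a compact neighbourhood $U\subset\inter K'$ of $K$ with $|f|>a$ on $U\setminus\inter K$. As in Hilbert's lemniscate theorem, we first find $g$, holomorphic near $K'$, with
\begin{equation}\label{lemn}
|g|<1\ \text{ on } K,\qquad |g|>1\ \text{ on } K'\setminus\inter U.
\end{equation}
Let $\Omega\supset K'$ be a relatively compact smooth domain with Green function $\calG$. Let $\varphi$ be $0$ on $K$, $1$ on $\del\Omega$ and harmonic in between. The hypothesis on $K$ gives $\varphi>0$ on $\Omega\setminus K$. Also $\varphi=1-\int\calG(\cdot,y)\,d\mu(y)$ for a positive measure $\mu$ on $\del K$. Choose $c>0$ with $\varphi>2c$ on $K'\setminus\inter U$, and a compact neighbourhood $U_1$ of $K$ on which $\varphi<c/2$. Replace $\mu$ by a weakly close sum of positive rational point masses. The resulting subharmonic function $\varphi_1$ exceeds $c$ on $K'\setminus\inter U$. It is less than $c$ on $\del U_1$, and hence on $K$.

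Let $k$ be a large integer which clears the denominators. There are harmonic functions on $\Omega$ with arbitrarily prescribed conjugate periods along a fixed finite homology basis. So the conjugate periods of $k(\varphi_1-c)$ can be moved into $2\pi\ZZ$ by adding a harmonic function which is bounded on $K'$ independently of $k$. The sum is $\log|g|$ for a holomorphic function $g$, and \eqref{lemn} holds. After multiplying $g$ by a constant near $1$, we also have $dg\ne0$ on $K'\cap\{|g|=1\}$.

Now put $f_m=f+g^m+h_m$, where $h_m$ restores the $1$-jets on $\Lambda$ and tends to $0$ in a fixed finite-dimensional space of holomorphic functions on $M$. For large $m$, only the assertion about critical points needs proof. Suppose that $p_m\in K'\setminus\inter K$ are critical points of $f_m$ with $|f_m(p_m)|\le a$, and that $p_m\to p$ along a subsequence. Then $g(p_m)^m$ is bounded, so $|g(p)|\le1$. Thus $p\in U\setminus\inter K$ and $|f(p)|>a$. It follows that $g(p_m)^m$ is also bounded away from $0$, so $|g(p)|=1$. But then $mg^m\,dg/g$ is unbounded at $p_m$, whereas it equals $-d(f+h_m)$ there.
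\end{proof}

\subsubsection*{The combinatorics}

\begin{prop}\label{propf}
There is a semiproper function $f$ on $M$, with at least one critical point, such that:
\begin{itemize}
\item[a)] all critical points are simple, their values have distinct nonzero moduli, and these values do not accumulate in $\CC$;
\item[b)] each critical value either lies on $i(0,\infty)$ or has an argument which is an irrational multiple of $\pi$;
\item[c)] each component of $f^{-1}(i\RR)$ containing a critical point is isomorphic to $\widehat\Gamma_2$ or $\widehat\Gamma_3$, with its cyclic orders, the upward directions of its edges and the order of the heights of its vertices; these components generate $H_1(M)$.
\end{itemize}
If $M$ is a finitely punctured compact surface, $f$ can be chosen meromorphic, with a pole at each puncture.
\end{prop}
\begin{proof}
There is an exhaustion of $M$ by smooth compact domains $K_j$, with $K_0$ a disk, in which $K_{j+1}$ is obtained by attaching one piece to each boundary curve of $K_j$. All of these pieces are annuli, except for at most one, which is a pair of pants or a torus with two holes. For infinite topology this is the simple exhaustion of \cite{FMM}; for finite topology it is elementary, and only annuli occur from some stage on.

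When there is an exceptional piece, choose in its interior a domain $N_j$ which is an annulus parallel to one of the new boundary curves, or a torus with one hole, respectively. Then $H_1(M)=\bigoplus H_1(N_j)$. Replace $N_j$ by the neighbourhood given by Lemma~\ref{spine}, and let $w_j:N_j\to\CC$ be the projection of the model cover, with central line $i\RR$. Since $H_1(K_j\cup N_j)$ injects into $H_1(M)$, the complement of $K_j\cup N_j$ has no relatively compact component.

We construct functions $f_j$, holomorphic near $K_j$, with $|f_j|>j+2$ and $df_j\neq0$ on $\del K_j$, whose critical points in $K_j$ satisfy a) and b). Begin with $f_0=4z^2+e^{i}$ on a coordinate disk $K_0=\{|z|\le1\}$. Given $f_j$, extend it to $N_j$, if this is present, by
\begin{equation}\label{lake}
f_j=ic_j+\varepsilon_jw_j .
\end{equation}
Here $c_j\in(j+1,j+2)$ is not the modulus of an earlier critical value. We take $\varepsilon_j>0$ so small that $j+1<|f_j|<j+2$ on $N_j$ and the critical values still have distinct moduli. Apply Lemma~\ref{extend} with $K=K_j\cup N_j$, $K'=K_{j+1}$, $a=j+1$, $a'=j+3$, and with $\Lambda$ the set of critical points in $K$. A close approximation has no other critical points in $K$. Move $\del K_{j+1}$ slightly so that it avoids the critical points.

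Now add small holomorphic functions $h$ whose $1$-jets vanish on $\Lambda$. If $dh\ne0$ at a degenerate critical point, adding a small multiple of $h$ splits it into simple ones. The derivative of the critical value at a simple critical point $p$, in the direction $h$, is $h(p)$. So a generic small perturbation gives a function $f_{j+1}$ whose critical points in $K_{j+1}\setminus K$ are simple, and have values with new, distinct moduli greater than $j+1$ and with arguments which are irrational multiples of $\pi$.

If the approximations are close enough, the $f_j$ converge to a function $f$ which has the same critical points and critical values in $K_j$ as $f_j$, and satisfies
\begin{equation}\label{ridge}
|f|>j+2\quad\text{on }\del K_j.
\end{equation}
So $f$ is semiproper, and a) and b) hold.

When $M$ is a finitely punctured compact surface, we stop instead at an index $J$ for which $K_J$ contains all the $N_j$. Let $\Lambda$ be the set of critical points of $f_J$ in $K_J$. Approximate $f_J$ by a meromorphic function with poles only at the punctures and with the same $1$-jets on $\Lambda$. For large $d$, consider the space of functions with poles of order at most $d$ at the punctures and with vanishing $1$-jets on $\Lambda$. By Riemann--Roch, adding a small element of this space makes every puncture a pole of order exactly $d$. Further small perturbations within the space do not change the number of critical points. Again by Riemann--Roch, they can have arbitrary $1$-jets at any two points of $M\setminus\Lambda$. As before, a generic one gives a) and b). This function $f$ is proper, and \eqref{ridge} holds for $j\le J$.

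It remains to check c), in both cases. On $N_j$ the function $f$ is as close as we please to \eqref{lake}, with the same critical points and values. Near $\Gamma_n$ it is therefore the composition of \eqref{lake} with a conformal map close to the identity; at the vertices one obtains this map by taking square roots. So $f^{-1}(i\RR)$ contains a copy $\Gamma^j$ of $\Gamma_n$ which carries the homology of $N_j$ and has the correct structure near it. The vertices of the $\Gamma^j$ are the only critical points in $f^{-1}(i\RR)$.

Follow an edge of $f^{-1}(i\RR)$ which leaves a vertex of $\Gamma^j$ and is not in $\Gamma^j$. The function $\im f$ is monotone along it. Since $f$ is semiproper, the edge either maps onto a half-line or ends at a vertex of some $\Gamma^k$. We must exclude the second possibility. If $k\ne j$, say $k<j$, then $|f|<j+2$ at both ends of the edge and hence along it. But the edge crosses $\del K_j$, contrary to \eqref{ridge}. If $k=j$, the edge creates a new cycle in $f^{-1}(i\RR)$. Since the graphs $\Gamma^l$ generate $H_1(M)$, some nonzero cycle in $f^{-1}(i\RR)$ then bounds in $M$. So $\re f$ vanishes on the boundary of a relatively compact domain, contrary to the maximum principle.
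\end{proof}

\subsubsection*{Separating the critical values}
Let $V$ be the set of critical values of $f$. Put $V_0=V\cap i\RR$ and $V_1=V\setminus V_0$. The function $P$ has critical points of its own, which must also be separated. We use a lacunary series for which they can be located explicitly.

\begin{prop}\label{propP}
For each large $L$ there is a continuous family of semiproper entire functions $P_b$, $b\in[-B,B]^{V_0}$, which are polynomials if $V$ is finite, with the following properties.
\begin{itemize}
\item[a)] $P_0$ maps $i\RR$ increasingly onto itself. The points $P_0(y)$, $y\in V_0$, are at least $L$ apart, and $P_b(y)=P_0(y)+b_y$.
\item[b)] The strips $S(0,3L)$ and $S(\re P_b(y),3L)$, $y\in V_1$, are pairwise disjoint and contain no critical values of $P_b$.
\item[c)] Every critical point $p$ of $P_b$ is simple. The strip $S(\re P_b(p),3L)$ contains no point of $P_b(V)$, and the component of its preimage containing $p$ is a double cover branched only at $p$.
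\end{itemize}
\end{prop}
\begin{proof}
For $y\in V_0$ choose an entire function $u_y$ which equals $1$ at $y$ and $0$ on the rest of $V_0$, and is a polynomial if $V$ is finite. After multiplying it by a high power of $z/y$, we may assume that $\sum|u_y|$ converges locally uniformly. Put $U(r)=B\sup_{|z|\le r}\sum|u_y(z)|$. We shall choose radii $r_0<r_1<\cdots$ and $a_0>0$, and set
\[
P_b(z)=\sum_{j\geq0}(-1)^ja_jz^{3^j}+\sum_{y\in V_0}b_yu_y(z),\qquad a_{j+1}=\tfrac13a_jr_j^{-2\cdot3^j}.
\]
Note that $P_0(it)=i\sum a_jt^{3^j}$. Write $\zeta_j=(z/r_j)^{3^j}$ and $m_j=a_jr_j^{3^j}$. The terms of index $j$ and $j+1$ in the first series add up to $(-1)^jm_j(\zeta_j-\zeta_j^3/3)$, and the ratio of their moduli is $|\zeta_j|^2/3$. Let $\kappa$ be a large absolute constant. Our radii will satisfy $(r_{j+1}/r_j)^{3^j}\ge\kappa$, so that
\begin{equation}\label{lac}
|\zeta_{j+1}|\le(|\zeta_j|/\kappa)^3,\qquad m_{j+1}\ge\kappa^3m_j/3 .
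\end{equation}

\noindent\emph{Choice of the radii.} List $V$ as $y_1,y_2,\dots$ in order of increasing modulus, and put $y_0=0$. Choose intervals $[\alpha_k,\alpha_k']\subset(|y_k|,|y_{k+1}|)$ with $\alpha_k<\alpha_k'$ and $\alpha'_0/\alpha_0\ge\kappa^{3/2}$. Put $r_0=\alpha_0$, and choose $a_0$ with $m_0\ge\kappa(L+U(4\alpha_0'))$. For indices $0=j_0<j_1<\cdots$ to be determined, let
\[
r_{j_k}=\alpha_k,\qquad r_{j+1}=\kappa^{3^{-j}}r_j\quad\text{for } j_k\le j<j_{k+1}-1 .
\]
The series $\sum3^{-j}$ converges. So if $j_k$ is large, the radii of the $k$th run stay in $[\alpha_k,\alpha'_k]$ no matter how long the run is; for $k=0$ this holds by the choice of $\alpha_0'/\alpha_0$. On the other hand, $m_j\to\infty$ as a run is prolonged. We can therefore choose $j=j_k$, $k\ge1$, inductively so large that the $k$th run stays in its interval and
\begin{equation}\label{choice}
(|y_k|/\alpha'_{k-1})^{3^{j-1}}\ge\kappa,\qquad(|y_k|/\alpha_k)^{3^j}\le1/\kappa,\qquad m_{j-1}\ge\kappa\, U(4\alpha_k').
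\end{equation}
If $y_k\in V_1$ we also require $|\cos(3^j\arg y_k)|\ge1/2$. This holds for infinitely many $j$, because the distance from $3^j\arg y_k$ to $\pi/2+\pi\ZZ$ is never zero and is tripled at the next step whenever it is less than $\pi/6$.

The first inequality in \eqref{choice} ensures \eqref{lac} at the passage between runs. If $V$ is infinite, then $r_j\to\infty$ and the series converges on $\CC$. If $V$ has a last element $y_k$, we take any interval $[\alpha_k,\alpha_k']$ beyond $|y_k|$, require also that $3^{j_k}$ exceed the degrees of the $u_y$, and end the series with the term of index $j_k$. In that case only indices $j<j_k$ are considered in the next paragraph.

\smallskip
\noindent\emph{The critical points.} On the annulus $\{1/4\le|\zeta_j|\le4\}$, \eqref{lac} gives $|\zeta_l|\ge\kappa/2$ for $l<j$ and $|\zeta_l|\le2/\kappa$ for $l>j$. Also $|\sum b_yu_y|\le m_j/\kappa$ there. Hence
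\begin{equation}\label{layer}
P_b=(-1)^jm_j\big(\zeta_j-\zeta_j^3/3+O(1/\kappa)\big),
\end{equation}
with an absolute constant. Since $\zeta_j$ is a local coordinate, Cauchy's estimates allow us to differentiate this on smaller annuli. So there is a simple critical point $p$ near each of the $2\cdot3^j$ points where $\zeta_j=\pm1$, and
\begin{equation}\label{cv}
P_b(p)=\pm\tfrac23m_j+O(m_j/\kappa).
\end{equation}
On the circles $|\zeta\mp1|=1/2$ the cubic $\zeta-\zeta^3/3$ differs from $\pm2/3$ by more than $1/5$. Therefore a neighbourhood of $p$ is mapped properly, with degree two, onto the disk of radius $m_j/10$ about $P_b(p)$. On the circle $|\zeta_j|=3$ we have $|P_b|\ge5m_j$, and $zP_b'=(-1)^j3^jm_j(\zeta_j-\zeta_j^3+O(1/\kappa))$ has winding number $3^{j+1}$. The first fact shows that $P_b$ is semiproper when $V$ is infinite. The second shows that $P_b$ has $3^{j+1}-1=\sum_{l\le j}2\cdot3^l$ critical points inside this circle. So we have found them all; for finite $V$ this uses that the degree is $3^{j_k}$.

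\smallskip
\noindent\emph{The images of $V$.} Let $j=j_k$ and $\mu_k=a_j|y_k|^{3^j}$. By \eqref{lac} and \eqref{choice},
\[
P_b(y_k)=(-1)^ja_jy_k^{3^j}\big(1+O(1/\kappa)\big),\qquad \kappa\, m_{j-1}\le\mu_k\le m_j/\kappa .
\]
If $y_k\in V_1$, it follows that $\mu_k/3\le|\re P_b(y_k)|\le2\mu_k$.

When the numbers $m_j$ and $\mu_k$ are arranged in a single increasing sequence, the first is at least $\kappa L$ and each is at least $\kappa$ times its predecessor. Together with \eqref{cv}, this gives a), b) and all of c) except the last assertion. For that, observe that all critical values in $S(\re P_b(p),3L)$ are within $O(m_j/\kappa)$ of $P_b(p)$. So they lie in the rectangle cut from the strip by $|\im(w-P_b(p))|<m_j/20$. This rectangle is contained in the disk of radius $m_j/10$ above, so the component over it which contains $p$ is a double cover branched only at $p$. The rest of the strip consists of two half-strips without critical values, and the same conclusion therefore holds over the whole strip.
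\end{proof}

\subsubsection*{Proof of the main theorems}
Fix a large $L\ge L_1$, and take $f$ and $P_b$ as above. The function $P_b\circ f$ is semiproper. By Proposition~\ref{propP}~c), no critical point of $P_b$ lies in $V$, so the critical points of $P_b\circ f$ are simple. They are of three kinds.

Suppose first that $v$ is the critical point of $f$ over some $y\in V_1$. By Proposition~\ref{propP}~a) and b), it is the only critical point of $P_b\circ f$ over $S(\re P_b(y),3L)$. So its component over this strip is a double cover branched only at $v$.

Suppose next that $f(v)=p$ is a critical point of $P_b$. The component in Proposition~\ref{propP}~c) is simply connected and misses $V$, so $f$ is a trivial covering over it. Again the component of $v$ over $S(\re P_b(p),3L)$ is a double cover branched only at $v$.

The remaining critical points are the vertices of the graphs in Proposition~\ref{propf}~c). They are the only critical points over $S=S(0,3L)$. Assume that $V_0\neq\emptyset$ and fix $y_*\in V_0$. Since $S$ contains no critical values of $P_b$, there is an inverse branch $\phi_b:S\to\CC$ of $P_b$ with $\phi_b(P_b(y_*))=y_*$. By Rouch\'e's theorem it depends continuously on $b$. For $b=0$ it maps $i\RR$ increasingly onto itself. For each $y\in V_0$, the set of $b$ with $\phi_b(P_b(y))=y$ is open, closed and contains $0$, so this identity holds for all $b$. Also $\phi_b(S)$ misses $V_1$.

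The restriction of $P_b\circ f$ to $f^{-1}(\phi_b(S))$ is the pullback of the branched cover $f$ by $\phi_b$. For $b=0$, Proposition~\ref{propf}~c) says that its branched components are covers of type $2$ or $3$, which generate $H_1(M)$. As $b$ varies, the critical values $P_0(y)+b_y$ move horizontally and the monodromy does not change. So these components vary continuously, keep their types and their critical points, and still generate $H_1(M)$.

Index these components by $i$, and for $s\in\calS$ define
\[
W_s=P_{b(s)}\circ f,\qquad b(s)_{f(v)}=\xi_v+(s_i)_v\quad\text{for each critical point $v$ of the $i$th component.}
\]
Restrict each of the covers found above to the concentric strip $S(x_0,L)$. Those of the first two kinds become blocks of type $1$. The $i$th cover of the third kind becomes a block with parameter $s_i$. These blocks are disjoint: if two of them met, one would be contained in the enlargement of the other to $S(x_0,3L)$, which has no additional critical points. Hence $W_s$ is an $L$-admissible family on $M$.

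By Theorem~\ref{period}, some $W_s$ has trivial holonomy. By Proposition~\ref{embed}, $\im W_s$ is then the height function of a proper conformal minimal embedding of $M$ with $|K|\le C$. This proves Theorem~\ref{main1}.

If $M$ is a finitely punctured compact surface, then $f$ is meromorphic and $P_b$ is a polynomial. So $W_s$ has finitely many critical points, and the total curvature is finite. This proves Theorem~\ref{main2} and Corollary~\ref{topol}. \hfill$\square$

\medskip
In the last case $W_s$ has a pole of order at least $3$ at every puncture, whereas an end asymptotic to a vertical plane corresponds to a simple pole \cite{HNST}. This justifies the statement about the ends made after Corollary~\ref{topol}.

\end{document}
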